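\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\def\HitSet{\textsc{HitSet}}
\def\Stride{\textsc{Stride}}
\def\Query{\textsc{Query}}
\def\Dstar{D_\star}
\def\eps{\epsilon}
\def\rank{\mathrm{rank}}
\def\pick{\mathsf{pick}}
\def\pr{\mathsf{pr}}
\def\Top{\mathsf{top}}
\def\bud{\mathsf{budget}}
\def\band{\mathsf{band}}
\def\light{\mathsf{light}}

\title{Exact Distances under Multiple Edge Failures:\\ Quadratic Space and Arbitrary Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $d$ be any constant. Duan and Ren showed that exact distances in an undirected weighted graph under $d$ edge failures can be reported in $O(1)$ time by an oracle of size $O(n^4)$. We give two smaller oracles.

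When the edge weights are within a constant factor of each other, we obtain size $O(n^2)$, which is optimal. The query time is $2^{2^{O(\log^* n)}}$, which grows more slowly than every iterated logarithm. The same construction has query time $O(1)$ and size $O(n^2\log^{(k)}n)$ for every fixed $k$. For arbitrary positive weights, we obtain query time $O(1)$ and size $n^2\log^{O(d)}n$, with no dependence on the weights. Whether size $O(n^2)$ and query time $O(1)$ can be achieved together remains open.
\end{abstract}

\section{Introduction}

Links in a network break, but usually only a few are broken at any moment. The \emph{$d$-failure model} describes this situation. We preprocess a graph $G=(V,E)$ with $n$ vertices. A query consists of two vertices $u,v$ and a set $D$ of at most $d$ edges, and asks for the distance from $u$ to $v$ in $G-D$.

Without failures, the distance matrix answers every query in constant time and occupies $n^2$ words. This paper studies how much more is needed for a constant number of failures.

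\subsection{Previous Works}

For $d=1$, Demetrescu, Thorup, Chowdhury, and Ramachandran \cite{DTCR08} obtained size $O(n^2\log n)$ and query time $O(1)$. Duan and Zhang \cite{DZ17} reduced the size to $O(n^2)$. For $d=2$, Duan and Pettie \cite{DP09} obtained size $O(n^2\log^3n)$ and query time $O(\log n)$. These results also hold for directed graphs. For $d=2$ and undirected unweighted graphs, Dey and Gupta \cite{DG24b} achieved size $\tilde O(n^2)$ and query time $O(1)$.

For larger constant $d$, the following exact oracles are known.
\begin{enumerate}[(1)]
\item Duan and Ren \cite{DR22} obtained size $O(n^4)$ and query time $O(1)$ for undirected weighted graphs.
\item Dey and Gupta \cite{DG24a} obtained size $O(n^2\log^2(nW))$ and query time $\log^{O(d^2)}(nW)$ for undirected graphs with integer weights in $[1,W]$.
\item Algebraic oracles \cite{BS19,KS23} handle directed graphs with small integer weights. The oracle of Karczmarz and Sankowski \cite{KS23} has size $O(n^2)$ on unweighted graphs, but its query time is $\tilde O(n)$.
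\end{enumerate}
Recent work has addressed computing all answers explicitly in optimal time \cite{HT26}, and approximating distances under polynomially many failures \cite{HLRS26}.

\paragraph{Quadratic size?} For $d\ge2$, each of the above oracles either spends a polylogarithmic factor more space than the distance matrix, or needs roughly linear time per query.

\begin{problem}\label{p1}
Does size $O(n^2)$ suffice for fast exact queries under $d$ edge failures?
\end{problem}

Even with logarithmic factors allowed in the size, these results leave the following open, already for $d=2$.

\begin{problem}\label{p2}
Can weighted graphs be handled with size $\tilde O(n^2)$ and query time $O(1)$?
\end{problem}

\subsection{Our Results}

Write $\log^{(k)}n$ for the $k$-fold iterated logarithm, truncated from below at $1$.

\begin{theorem}\label{thm:bounded}
Let $d$ and $W$ be constants, and let $G$ be an undirected graph with real edge weights in $[1,W]$. For every $1\le k\le\log^*n$, there is an exact distance oracle for $G$ under $d$ edge failures with size $O(n^2\log^{(k)}n)$ and query time $2^{2^{O(k)}}$. In particular, there is one with size $O(n^2)$ and query time $2^{2^{O(\log^*n)}}$.
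\end{theorem}

Size $O(n^2)$ is optimal for this class of graphs. In a complete graph with weights from $\{1+i/n:0\le i<n\}$, the distances determine all weights, so any oracle needs $\Omega(n^2\log n)$ bits.

\begin{theorem}\label{thm:weighted}
Let $d$ be a constant, and let $G$ be an undirected graph with arbitrary positive edge weights. There is an exact distance oracle for $G$ under $d$ edge failures with size $n^2\log^{O(d)}n$ and query time $O(1)$.
\end{theorem}

Theorem~\ref{thm:weighted} has the same hypotheses and query time as the main theorem of \cite{DR22}, and it settles Problem~\ref{p2}. Theorem~\ref{thm:bounded} answers Problem~\ref{p1} for bounded weights. Both oracles answer every query correctly, and the time bounds are worst-case. We do not achieve size $O(n^2)$ and query time $O(1)$ simultaneously. As in \cite{DR22}, our preprocessing enumerates all failure sets.

\subsection{Notation}

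We use a word RAM with $\Theta(\log n)$-bit words and measure size in words. A path length occupies one word, and lengths can be added and compared in constant time. Hidden constants may depend on $d$. We assume that $G$ is simple and connected.

Fix a small perturbation of the weights that preserves all strict inequalities between edge sets and gives distinct edge sets distinct weights. Let $\pi_H(u,v)$ be the resulting unique shortest path in a subgraph $H$, and let $\pi(u,v)=\pi_G(u,v)$. The unperturbed length of a path $P$ is $|P|$, and its subpath from $x$ to $y$ is $P[x,y]$. A path that does not exist has length $\infty$. A path is \emph{intact} if it contains no edge of $D$. The set of endpoints of edges in $D$ is $V(D)$.

The shortest path tree of $G$ rooted at $x$ is $T_x$, and $T_x(z)$ is its subtree rooted at $z$. Every tree edge has an \emph{upper} and a \emph{lower} endpoint. We store all these trees with distances, DFS intervals, and level ancestor structures \cite{BF04}. This takes $O(n^2)$ space and lets us test in $O(1)$ time whether $\pi(x,z)$ is intact.

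\section{An Overview of Our Oracles}

\paragraph{The starting point.} We keep the recursion of Duan and Ren \cite{DR22}. The path $P=\pi_{G-D}(u,v)$ consists of a few shortest paths of $G$, and it suffices to find an edge of $P$ outside the first and last of them. Their tool is the \emph{maximiser}. Given a set of edges known to be intact, it is the failure set outside these edges that makes the distance largest. Either it hits $P$, or it reveals $|P|$. We call the edges known to be intact \emph{protected}. They describe the protected edges by two additional vertices, which leads to size $n^4$.

\paragraph{Coarse protection.} We describe the protected edges by a rounded depth in $T_u$, in the spirit of \cite{DG24a}. The maximiser may then hit the first segment of $P$. If fewer failures lie below the hit than before, we have made progress. Otherwise we have \emph{stalled} at a vertex of $P$ just above a failure. We can restart from a vertex nearby, but its shortest path tree is different, and the same failures may cause another stall at each distance scale.

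\paragraph{Anchors.} Our main observation is that remembering \emph{one} failure at each end of $P$ suffices. We call it the \emph{anchor}, and we round depths more finely near its depth. If the anchor is $a$, a stall at a failure $w$ brings us much closer to $w$ than $w$ is to $a$. We then make $w$ the anchor. Along a shortest path, this can happen only $O(d^2)$ times (Lemma~\ref{lem:geodesic}).

\paragraph{Removing the logarithms.} For bounded weights, we restart at a vertex whose distance to the anchor is nearly a power of two, as in \cite{DTCR08}. Advancing by $R$ edges along $P$ then needs only $\mathrm{polylog}(R)$ table entries per pair of vertices. We keep these entries only for a sparse set of pairs. To reach such a pair, we advance by $\mathrm{polylog}(R)$ edges using the same structure recursively. Sampling was also used to remove the logarithm for one failure in \cite{DZ17}.

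\paragraph{Arbitrary weights.} In general there may be no vertex at a convenient distance from the anchor. We instead pay for naming the anchor with the vertex priorities of Bernstein and Karger \cite{BK09}; related landmarks appear in \cite{DG24b}. We arrange that the anchor lies on a heavy path that meets the known part of $P$, so only its depth is expensive to name. To avoid any dependence on the weights, we round distances in a logarithmic metric.

\section{An Exact Distance Oracle for Edge Failures}

This section recalls the framework of \cite{DR22}, with hitting edges in place of hitting vertices. A path is \emph{$r$-decomposable} if it is a concatenation of at most $r+1$ shortest paths of $G$, called \emph{segments}, with at most one edge between consecutive segments.

\begin{theorem}[{\cite[Theorem 2]{ABKCM02}}]\label{thm:restore}
If $\pi_{G-D}(u,v)$ exists, then it is $|D|$-decomposable.
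\end{theorem}

For fixed $D$, let $\rank(u,v)$ be the least $r$ such that $\pi_{G-D}(u,v)$ is $r$-decomposable.

An \emph{instance} is a tuple $(u,v,D,A,B)$, where $A$ is a prefix and $B$ is a suffix of $P=\pi_{G-D}(u,v)$. We require $A$ and $B$ to be vertex-disjoint shortest paths of $G$, possibly single vertices. The procedure $\HitSet(u,v,D)$ must return a number $L$ and a set $H$ of edges such that:
\begin{enumerate}[(a)]
\item $L\ge|\pi_{G-D}(u,v)|$;
\item for every instance $(u,v,D,A,B)$, either $L=|P|$, or $H$ contains an edge of $P$ outside $A\cup B$.
\end{enumerate}

\begin{lemma}\label{lem:reduction}
If $\HitSet$ takes time $\tau\ge2$, then distance queries take time $\tau^{O(d)}$.
\end{lemma}
\begin{proof}
Define $\Query(u,v,r)$ as follows. If $\pi(u,v)$ is intact, return its length. Otherwise, if $r=0$, return $\infty$. Otherwise compute $(L,H)=\HitSet(u,v,D)$, and return the minimum of $L$ and of
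\[\Query(u,p,r-1)+|pq|+\Query(q,v,r-1)\]
over all edges $pq\in H\setminus D$, in both orientations. We answer the query by $\Query(u,v,d)$. The time bound is clear, and no call returns less than the true distance.

By Theorem~\ref{thm:restore}, it suffices to show by induction on $r$ that a call is exact whenever $\rank(u,v)\le r$. We may assume that $\pi(u,v)$ is not intact. Let $A$ consist of the vertices $q\in P$ such that $\pi(u,q)$ is intact and $\pi(q,v)$ is not. Define $B$ symmetrically. This gives an instance. If $L\ne|P|$, then $H$ contains an edge $pq$ of $P$ outside $A\cup B$, with $p$ before $q$.

Fix an $r$-decomposition of $P$. If $pq$ is not in the last segment, then $\rank(u,p)\le r-1$. If it is, then $\pi(p,v)$ is intact. Since $pq$ is not in $B$, the path $\pi(u,p)$ is intact too, and $\rank(u,p)=0$. By symmetry $\rank(q,v)\le r-1$. Hence both recursive calls are exact.
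\end{proof}

\section{The $\HitSet$ Structure}\label{sec:hitset}

\paragraph{Warm-up.} The following fact explains why one anchor is enough. Here $\delta(p,q)=|\pi(p,q)|$.

\begin{lemma}\label{lem:geodesic}
Let $x_1,\dots,x_N$ be distinct vertices appearing in this order on a shortest path. Let $a_0,\dots,a_N$ be vertices with $\delta(x_k,a_k)\le\delta(a_{k-1},a_k)/5$ for all $k\ge1$. Then the ordered pairs $(a_{k-1},a_k)$ are distinct.
\end{lemma}
\begin{proof}
Suppose that the pairs with indices $i<l$ are equal. Let $\Delta$ be the maximum of $\delta(a_{k-1},a_k)$ over $i<k\le l$. Then $\delta(x_k,a_k)\le\Delta/5$ for all $i\le k\le l$. Since $a_i=a_l$, we have $0<\delta(x_i,x_l)\le2\Delta/5$. Thus any two of $x_i,\dots,x_l$ are within distance $2\Delta/5$, and any two of $a_i,\dots,a_l$ are within distance $4\Delta/5$. This contradicts the definition of $\Delta$.
\end{proof}

\subsection{The Data Structure}

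We work inwards from the two ends of $P$, called the left and right \emph{sides}. We state definitions for the left side, and the right side is symmetric.

A side has a \emph{root} $x$, a \emph{cursor} $z$, and a \emph{ruler} $f$. The ruler maps the vertices of $T_x(z)$ to a totally ordered set and is nondecreasing along downward paths. Each of our rulers is specified by $O(1)$ words and can be evaluated in $O(1)$ time.

The \emph{level} $\lambda$ of the side is the minimum of $f$ over the upper endpoints of the failed edges of $T_x(z)$. It is $\infty$ if there are no such edges. The side \emph{protects} the edges of $\pi(x,z)$, and all edges of $T_x(z)$ whose upper endpoint has ruler value less than $\lambda$. If $\pi(x,z)$ is intact, then no protected edge is in $D$.

A \emph{key} consists of the roots, cursors, rulers, and levels of both sides. It determines the protected edges. For a key with roots $x$ and $y$, let $\Dstar$ maximise $|\pi_{G-D'}(x,y)|$ over all sets $D'$ of at most $d$ unprotected edges, and let $\ell$ be this maximum. A \emph{lookup} of the key returns $(\Dstar,\ell)$.

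Fix an instance. The left side is \emph{valid} if its root and cursor lie on $A$ in this order, possibly coinciding. The right side is valid if the same holds on $B$, read from $v$. A lookup with valid sides \emph{succeeds} if $\ell=|P[x,y]|$, or if $\Dstar$ contains an edge of $P[x,y]$ outside $A\cup B$.

\begin{lemma}\label{lem:lookup}
Suppose that a lookup with valid sides does not succeed. Then for one side, say the left, $\Dstar$ contains an edge that lies in both $A$ and $T_x(z)$. Its lower endpoint $z^+$ satisfies one of the following:
\begin{enumerate}[(i)]
\item $T_x(z^+)$ has fewer failed edges than $T_x(z)$;
\item some $w\in V(D)$ lies in $T_x(z^+)$ and has $f(z^+)=f(w)=\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
No edge of $D$ is protected, so $\ell\ge|P[x,y]|$. If $P[x,y]$ avoided $\Dstar$, equality would hold. Hence $P[x,y]$ contains an edge $e\in\Dstar$, and we may assume that $e$ lies in $A$. The part of $A$ starting at $x$ is a downward path in $T_x$ through $z$. Since $e$ is unprotected, it lies in $T_x(z)$ and $f(z^+)\ge\lambda$.

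In particular $\lambda\neq\infty$. Let $w$ be the upper endpoint of a failed edge of $T_x(z)$ with $f(w)=\lambda$. If (i) is false, then $w\in T_x(z^+)$, and therefore $f(z^+)\le f(w)=\lambda$.
\end{proof}

After such a lookup we \emph{advance} this side by setting its cursor to $z^+$. It remains valid. If (i) is false, we call the advance a \emph{stall} with \emph{witness} $w$.

\subsection{The $\HitSet$ Algorithm}\label{sec:runs}

In each of the next two sections we define a \emph{run} for every instance. A run is a sequence of steps that ends with a successful lookup. It may use knowledge of $P$, $A$, and $B$. However, each step only chooses among $O(1)$ options that can be computed in $O(1)$ time from $D$, the stored tables, and the earlier steps. Typical choices are a side, an edge of $\Dstar$, or a witness in $V(D)$. All remaining ties are broken in a fixed way.

We store $(\Dstar,\ell)$ for exactly those keys that occur in some run. A static dictionary \cite{FKS84} does this in linear space, with worst-case constant lookup time.

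Suppose that all runs have at most $N$ steps. The procedure $\HitSet(u,v,D)$ tries every sequence of at most $N$ choices, always computing the levels from $D$. It abandons a sequence if a step is undefined or a key is absent. It also abandons a sequence at a lookup unless
\[\pi(u,x),\quad\pi(x,z),\quad\pi(\bar z,y),\quad\pi(y,v)\]
are all intact, where $z$ and $\bar z$ are the two cursors. Over all lookups performed, it returns the minimum $L$ of $|\pi(u,x)|+\ell+|\pi(y,v)|$ and the union $H$ of the sets $\Dstar$.

The checks ensure that no edge of $D$ is protected, which gives property (a). The run of each instance is among the sequences tried, which gives property (b). The running time is $2^{O(N)}$. It remains to design short runs that use few keys in total.

\section{Bounded Weights: Quadratic Space}

We now prove Theorem~\ref{thm:bounded}. In this section $\delta(p,q)=|\pi(p,q)|$, and hidden constants may also depend on the integer $W$.

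\subsection{The Rulers}

For an integer $t$, let $\sigma(t)$ be obtained by keeping the sign and the nine leading bits of $|t|$, and clearing the other bits. The function $\sigma$ is nondecreasing and computable in $O(1)$ time \cite{FW93}. Moreover,
\begin{equation}\label{eq:round}
\sigma(t)=\sigma(t')\quad\Longrightarrow\quad|t-t'|\le|t|/256.
\end{equation}
For integers $R\ge4$ and $0\le\rho\le WR$, define the ruler
\[f_{R,\rho}(w)=\bigl(\sigma(t(w)),\ \sigma(t(w)-\rho)\bigr),\qquad t(w)=\min\{\lfloor\delta(x,w)\rfloor,\,2WR\},\]
where $x$ is the root. Pairs are ordered lexicographically. This ruler has $O(\log R)$ possible values.

We also store a level ancestor structure for a subdivision of each $T_x$ in which $w$ has depth $\lfloor\delta(x,w)\rfloor$. These structures take $O(n^2)$ space in total.

\subsection{The Run}

Let $R_0<R_1<\cdots$ be integers, to be fixed below. For every $i\ge1$ and every pair $(b,q)$ such that $\pi(b,q)$ has exactly $R_{i-1}$ edges, we store a vertex $\pick(b,q)$. It lies on the first $\lfloor R_{i-1}/W\rfloor$ edges of $\pi(b,q)$, and will also be fixed below. This table has size $O(n^2)$.

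We define procedures $\Stride_i$. On any instance, $\Stride_i$ does one of the following:
\begin{itemize}
\item it performs a successful lookup, which ends the whole run;
\item it returns the vertex of $A$ that is $R_i$ edges from $u$, or the vertex of $B$ that is $R_i$ edges from $v$, together with its side.
\end{itemize}
The run is $\Stride_i$ for the least $i$ with $R_i\ge n$. This call cannot return a vertex, so it must succeed.

Write $R=R_i$, and $S=R_{i-1}$ if $i\ge1$. Each side maintains a \emph{base} $b$, an \emph{anchor} $a$, and the \emph{radius} $\rho=\lfloor\delta(b,a)\rfloor$. Initially $b=a=u$ on the left and $b=a=v$ on the right. The procedure repeats the following \emph{phase}.

\begin{enumerate}
\item \emph{Choose the roots.} If $i=0$, the roots are the bases. If $i\ge1$, call $\Stride_{i-1}$ on the instance restricted to the part of $P$ between the bases. Suppose that it returns $q$ on the side with base $b$.

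If $b$ is within distance $S/3$ of $V(D)$, this side \emph{jumps}: its base and anchor both become $q$, and the phase ends. Otherwise its root is $\pick(b,q)$, and the root of the other side is that side's base.

\item \emph{Advance.} Set each cursor to its root. Perform lookups and advances, where each side uses the ruler $f_{R,\rho}$ for its own radius. If a cursor gets at least $R$ edges from its root, return the required vertex, using a level ancestor query. Otherwise stop at the first stall.

\item \emph{Move.} Let the stalled side have root $x$, new cursor $z^+$, and witness $w$. Put $g=t(w)-t(z^+)$, and let $\hat g$ be the least element of $\{0,1,2,4,\dots\}$ with $\hat g\ge g$. The new anchor is $w$. The new base is the first vertex $b$ of $\pi(x,w)$ with $t(b)\ge t(w)-\hat g$.
\end{enumerate}

\begin{claim}\label{cl:move}
Consider a move from base $b_0$ and anchor $a_0$, and let $h=\delta(b_0,x)$. The new base $b$ lies on $\pi(x,z^+)$ strictly after $x$, and
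\begin{equation}\label{eq:move}
\delta(b,w)\le\bigl(\delta(a_0,w)+h\bigr)/32.
\end{equation}
The new radius is at most $WR$ and belongs to a fixed set of $O(\log R)$ integers.
\end{claim}
\begin{proof}
We have $t(z^+)<WR$, so \eqref{eq:round} gives $t(w)<2WR$. Hence $t$ equals $\lfloor\delta(x,\cdot)\rfloor$ on $\pi(x,w)$ and is strictly increasing there. Let $\rho_0$ be the old radius. By \eqref{eq:round},
\[g\le\min\{t(w),\,|t(w)-\rho_0|\}/256.\]
Thus $g\le\hat g\le2g<t(w)$, which gives the position of $b$. If $g=0$, then $b=w$. Otherwise $\delta(b,w)<2g+1$. In both cases $\delta(b,w)\le4g$.

By the triangle inequality, $|\delta(x,w)-\delta(b_0,a_0)|\le\delta(a_0,w)+h$. The right-hand side is either $0$ or at least $1$. After rounding, we get $|t(w)-\rho_0|\le2(\delta(a_0,w)+h)$, and \eqref{eq:move} follows. Finally, the new radius is at most $4g\le WR$ and differs from $\hat g$ by $O(W)$.
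\end{proof}

In particular, the bases move strictly inwards along $A$ and $B$, and the sides are always valid.

\begin{lemma}\label{lem:phases}
A call to $\Stride_i$ has $O(d^3)$ phases. Step 2 performs at most $2d+1$ lookups in each phase.
\end{lemma}
\begin{proof}
In Step 2, each side makes at most $d$ advances that are not stalls. This gives the second statement. For the first, we count the jumps and moves of one side.

The bases from which two different jumps start are at distance at least $S$. They cannot both be within $S/3$ of the same vertex of $V(D)$. So there are at most $2d$ jumps.

Call a move \emph{rough} if $h>\delta(a_0,w)$. Then the root was obtained from $\pick$. Consequently $h\le S$, and the old base is at distance more than $S/3$ from $V(D)$. By \eqref{eq:move}, the new base is within $S/16$ of the witness. Suppose that two rough moves have the same witness $w$. Their new bases are within $S/8$ of each other, and the old base of the later move lies between them. That old base is therefore within $S/8+S/16<S/3$ of $w$, a contradiction. So there are at most $2d$ rough moves.

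Every other move satisfies $\delta(b,w)\le\delta(a_0,w)/16$. In a sequence of consecutive such moves, all anchors after the initial one lie in $V(D)$. By Lemma~\ref{lem:geodesic}, the sequence has length at most $(2d+1)^2$.
\end{proof}

\subsection{Counting the Keys}

Let $M_i$ be the maximum, over pairs $(u,v)$, of the number of different outputs of $\Stride_i$ on instances with ends $u$ and $v$. Put $M_{-1}=1$.

\begin{lemma}\label{lem:count}
There is an integer $c=c(d,W)$ such that the following hold for all $i$, whatever the table $\pick$ is.
\begin{enumerate}[(i)]
\item For each pair of roots, Step 2 of $\Stride_i$ uses at most $(\log R_i)^c$ different keys over all instances.
\item $M_i\le(M_{i-1}R_i)^c$.
\end{enumerate}
\end{lemma}
\begin{proof}
Given the roots, the keys of a phase are determined by the two radii and the following data for each lookup: the two levels, the side that advances, and the chosen edge of $\Dstar$. These are $O(d)$ items with $O(\log R_i)$ possibilities each. This proves (i).

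For (ii), record these items for each phase. Also record the output of the recursive call, whether a jump occurs, and the number of edges from the root to the new base in a move. Given the current bases, these have at most $M_{i-1}$, $2$, and $R_i$ possibilities, respectively. Together with $(u,v)$, the record determines all bases, roots, and cursors in turn, and hence the output. The anchors need not be recorded, because only the radii enter the keys. By Lemma~\ref{lem:phases} there are $O(1)$ phases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
For a sufficiently large constant $R_*$, set
\[R_0=\max\{R_*,\lceil\log^{(k)}n\rceil\},\qquad R_i=2^{\lfloor R_{i-1}^{1/(2c)}\rfloor}.\]
Then $R_i\ge R_{i-1}^{2c}$, and hence $R_{i+2}\ge2^{R_i}$. By Lemma~\ref{lem:count}(ii) and induction, $M_i\le R_i^{2c}$.

The procedure $\Stride_0$ uses at most $n^2(\log R_0)^c=O(n^2\log^{(k)}n)$ keys. We fix the entries of $\pick$ for $i=1,2,\dots$ in turn. At stage $i$, the behaviour of $\Stride_{i-1}$ is already fixed.

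Let $S=R_{i-1}$, and sample each vertex independently with probability $p=(2c+1)W\ln S/S$. Each entry $\pick(b,q)$ has at least $S/W$ eligible vertices. Choose a sampled one if possible, and $b$ otherwise.

The expected number of vertex pairs that contain a sampled vertex is at most $2pn^2$. Any other pair of roots arises from a pair of bases and an output of $\Stride_{i-1}$ for which no eligible vertex is sampled. The expected number of these is at most
\[n^2M_{i-1}(1-p)^{S/W}\le n^2S^{2c}S^{-(2c+1)}=n^2/S.\]
We can therefore fix a sample for which $\Stride_i$ uses $O(n^2\log S/S)$ pairs of roots. Each pair contributes at most $(\log R_i)^c\le\sqrt S$ keys. Summing over $i\ge1$ gives
\[O\Bigl(n^2\sum_{i\ge1}\frac{\log R_{i-1}}{\sqrt{R_{i-1}}}\Bigr)=O(n^2)\]
further keys. This proves the size bound.

Since $R_{2k}\ge n$, the recursion has depth $O(k)$. By Lemma~\ref{lem:phases}, a run has $2^{O(k)}$ steps. Section~\ref{sec:runs} and Lemma~\ref{lem:reduction} give query time $2^{2^{O(k)}}$.
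\end{proof}

\section{Arbitrary Weights: Constant Query Time}

We now prove Theorem~\ref{thm:weighted}. To define the rulers, we first replace the weights by equivalent integers of polynomial bit length, a standard step (see \cite{FT87}).

Consider the inequalities $\omega(e)\ge1$ for all edges $e$, and $\omega(X)-\omega(Y)\ge1$ whenever the edge set $X$ has larger perturbed weight than $Y$. This system is feasible and has coefficients in $\{0,\pm1\}$. Apply Cramer's rule to a vertex of its polyhedron and clear the denominator. We obtain an integer solution with entries at most $|E|!$, which induces the same shortest paths in every subgraph. \emph{In this section, $\delta$ denotes distance in $G$ under these integer weights.} The lengths stored in the oracle remain the original ones.

\subsection{The Rulers}

\paragraph{Priorities.} Following \cite{BK09}, give each vertex an independent priority $\pr(x)\in\{0,\dots,\lceil\log n\rceil\}$ with $\Pr[\pr(x)\ge i]=2^{-i}$. Put $\bud(x)=10\cdot2^{\pr(x)}\log n$. Let $\Top(p,q)$ be the first vertex of maximum priority on $\pi(p,q)$.

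For $i<\lceil\log n\rceil$, a fixed path with more than $10\cdot2^i\log n$ vertices has no priority above $i$ with probability at most $n^{-5}$. By a union bound and Markov's inequality, we can fix the priorities so that
\begin{equation}\label{eq:budget}
\begin{gathered}
\text{every path }\pi(p,q)\text{ has at most }\bud(\Top(p,q))\text{ vertices, and}\\
\textstyle\sum_x\bud(x)=O(n\log^2n).
\end{gathered}
\end{equation}

\paragraph{Heavy paths.} In a rooted tree, join each internal vertex to one child with a largest subtree. These edges form the \emph{heavy paths}, and the other edges are \emph{light} \cite{ST83}. Let $\light_t(w)\le\log n$ be the number of light edges of $T_t$ on $\pi(t,w)$.

\paragraph{Bands.} For each pair $(x,a)$ we will choose a set $\Theta(x,a)$ of real \emph{thresholds}. Define
\[\band_{x,a}(w)=|\{\theta\in\Theta(x,a):\theta\le\delta(x,w)\}|.\]
The next lemma takes the place of Lemma~\ref{lem:geodesic}. It is proved in Section~\ref{sec:bands}.

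\begin{lemma}\label{lem:bands}
There are sets $\Theta(x,a)$ of size $O(\log^2n)$, with $\delta(x,a)\in\Theta(x,a)$, that have the following property. Let $x_0,\dots,x_N$ appear in this order on a shortest path, with repetitions allowed. Let $a_0,\dots,a_N$ and $w_1,\dots,w_N$ belong to a set $F\subseteq V$. Suppose that for every $k\ge1$:
\begin{enumerate}[(i)]
\item $w_k\ne a_{k-1}$, the vertex $x_k$ lies on $\pi(x_{k-1},w_k)$, and $\band_{x_{k-1},a_{k-1}}$ takes the same value at $x_k$ and $w_k$;
\item some vertex $z_k$ lies on both $\pi(x_k,w_k)$ and $\pi(x_k,a_k)$, and $\band_{x_k,x_k}$ takes the same value at $z_k$ and $a_k$.
\end{enumerate}
Then $N\le|F|^3$.
\end{lemma}

A side with root $x$, anchor $a$, and cursor $z$ uses the lexicographically ordered ruler
\[f(w)=\bigl(\band_{x,a}(w),\ \pr(t),\ \light_t(w)\bigr),\qquad t=\Top(z,w).\]
The first two coordinates are nondecreasing along downward paths. While the second is constant, $t$ is constant and the third is nondecreasing. So $f$ is a ruler, and it has $O(\log^4n)$ possible values.

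We tabulate $\Top$ and $\light$. To evaluate $\band_{x,a}$, we replace distances and thresholds by their ranks among the distances from $x$. We then search a fusion tree \cite{FW93} on $O(\log^2n)$ ranks. Thus $f$ is evaluated in $O(1)$ time, using $O(n^2\log^2n)$ space overall.

For a stall from $z$ to $z^+$ with witness $w'$, the equality $f(z^+)=f(w')$ implies that
\begin{equation}\label{eq:stall}
\begin{gathered}
\band_{x,a}(z^+)=\band_{x,a}(w'),\qquad \Top(z,z^+)=\Top(z,w')=:t,\\
\text{and }z^+,w'\text{ lie on the same heavy path of }T_t.
\end{gathered}
\end{equation}

\subsection{The Run}

Each side keeps a \emph{hint} $(x,p,w)$, where $x$ is its root. On the left side we maintain the following invariants:
\begin{itemize}
\item $x$ and $p$ lie on $A$ in this order, and $p$ lies on $\pi(x,w)$;
\item $w\in V(D)\cup\{u\}$ and $x=\Top(x,w)$;
\item $p$ and $w$ lie on the same heavy path of $T_x$.
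\end{itemize}
The initial hints are $(u,u,u)$ and $(v,v,v)$.

The run is divided into \emph{phases}. At the start of a phase, each side sets its cursor and anchor to its root and is declared \emph{loose}. We then perform lookups and advances. At the start of the phase, and after each of its advances, a side applies the first applicable rule below, if any.
\begin{enumerate}[(R1)]
\item If the side is loose and its cursor has reached or passed $p$, its anchor becomes $w$. The side is now \emph{fixed}.
\item If the side is loose and has just stalled with witness $w'$, its anchor becomes $w'$. The side is now fixed.
\item Suppose that the side is fixed and has just stalled from $z$ to $z^+$ with witness $w'$. If $\band_{x,a}(z)=\band_{x,a}(w')$, the side \emph{moves}: its hint becomes $(\Top(z,z^+),z^+,w')$, and a new phase begins.
\end{enumerate}
By \eqref{eq:stall}, a move preserves the invariants. The other side keeps its hint.

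\begin{lemma}\label{lem:wrun}
Each phase has $O(d)$ lookups, and a run has $O(d^3)$ phases.
\end{lemma}
\begin{proof}
Within a phase, a side makes at most $d$ advances that are not stalls, and it stalls at most once while loose. After a fixed side stalls, the band of its cursor is the least band of an upper endpoint of a failed tree edge below it. If its next advance is another stall, the new witness has this same band, and (R3) applies. This proves the first statement.

Suppose that the left side moves $N+1$ times. Let $x_0=u$. Let $x_k$ and $w_k$ be the root and witness produced by the $k$-th move, and let $a_k$ be the anchor at the time of move $k+1$. The roots appear in order on $A$. We check the conditions of Lemma~\ref{lem:bands} with $F=V(D)\cup\{u\}$.

In the $k$-th move, the old cursor $z$ is a proper ancestor of $w_k$ in the same band, and $x_k$ lies on $\pi(z,w_k)$. Since $\delta(x_{k-1},a_{k-1})$ is a threshold, $w_k\ne a_{k-1}$. This gives (i).

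If $a_k$ was set by (R1), then $a_k=w_k$, and (ii) holds with $z_k=w_k$. If it was set by (R2), let $z_k$ be the cursor after that stall. This cursor has not reached $p$, so it lies on $\pi(x_k,w_k)$. The anchor during that stall was $x_k$, so (ii) follows from \eqref{eq:stall}.

Hence $N\le(2d+1)^3$. The right side is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
By Lemma~\ref{lem:wrun}, runs have $O(1)$ steps, so queries take $O(1)$ time. We count the keys of all phases with given roots $x$ and $y$.

Consider an anchor set by (R1). It lies on one of the at most $1+\log n$ heavy paths of $T_x$ that meet the path from $x$ to the cursor. By \eqref{eq:budget}, its depth is at most $\bud(x)$.

Now consider an anchor set by (R2), and let $t=\Top(z,z^+)$. By \eqref{eq:stall}, it lies on the heavy path of $T_t$ through $z^+$, at depth at most $\bud(t)$. The vertex $t$ lies on $\pi(x,w)$, and $x=\Top(x,w)$. Hence $\bud(t)\le\bud(x)$.

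In both cases, once the cursors so far are known, the anchor has $O(\bud(x)\log n)$ possibilities. Each side sets its anchor in this way at most once per phase.

The keys of the phase are determined by these two anchors and the following data for each of the $O(d)$ lookups: the two levels, the advancing side, the chosen edge of $\Dstar$, and the rules applied. So there are at most $\bud(x)\,\bud(y)\log^{O(d)}n$ keys with roots $x$ and $y$. By \eqref{eq:budget}, the total is $n^2\log^{O(d)}n$.
\end{proof}

\subsection{Constructing the Bands}\label{sec:bands}

For a vertex $o$, let $r_o(p)=1+\delta(o,p)$ and
\[j_o(p,q)=\ln\Bigl(1+\frac{\delta(p,q)}{\min\{r_o(p),r_o(q)\}}\Bigr).\]
This is a version of the distance ratio metric of Gehring and Palka \cite{GP76} and Vuorinen \cite{Vuo85}. We omit $o$ when it is clear. By our bound on the integer weights, all values of $j$ are at most $n^{O(1)}$.

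\begin{claim}\label{cl:metric}
The function $j$ is a metric, and $|\ln r(p)-\ln r(q)|\le j(p,q)$. Moreover, split a shortest path at a vertex nearest to $o$. If $p,p',q',q$ lie in this order on one of the two parts, then $j(p',q')\le3j(p,q)$.
\end{claim}
\begin{proof}
The bound on logarithms follows from $|r(p)-r(q)|\le\delta(p,q)$. For the triangle inequality, suppose that $r(p)\le r(s)$. Then
\[e^{j(p,q)+j(q,s)}\ge\Bigl(1+\frac{\delta(p,q)}{r(p)}\Bigr)\Bigl(1+\frac{\delta(q,s)}{r(p)+\delta(p,q)}\Bigr)=1+\frac{\delta(p,q)+\delta(q,s)}{r(p)}\ge e^{j(p,s)}.\]
For the last statement, let $m$ be the splitting vertex, and assume that $p$ lies between $m$ and $q$. For any $s$ between $p$ and $q$, we have $r(p)\le r(m)+\delta(m,s)\le2r(m)+r(s)\le3r(s)$. Also $\delta(p',q')\le\delta(p,q)$. Now use $\ln(1+3\xi)\le3\ln(1+\xi)$.
\end{proof}

Fix $\eps=1/100$ and $\eta=\eps/(2n^3)$.

\begin{claim}\label{cl:threshold}
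For all vertices $x,a,o$ there is a set $\Theta(x,a,o)$ of $O(\log n)$ reals, containing $\delta(x,a)$, with the following property. If $z\in\pi(x,w)$ and no element of the set lies strictly between $\delta(x,z)$ and $\delta(x,w)$, then
\[j_o(z,w)\le\eps\,j_o(a,w)+\eta.\]
\end{claim}
\begin{proof}
Let $C=2/\eps$ and $\gamma=\eps e^{-2C}/6$. Choose $M=n^{O(1)}$ with $M\ge Ce^C$ and $M\ge1+\max j$. Let $\Gamma$ consist of $0$ and the numbers $\pm\gamma\eta(1+\gamma)^i$ for $i=0,1,\dots$, up to the first that exceeds $M$ in absolute value. Then $|\Gamma|=O(\log n)$. If an open interval avoids $\Gamma$ and has an endpoint $\tau$ with $|\tau|\le M$, its length is at most $\gamma(|\tau|+\eta)$. Define
\[\Theta(x,a,o)=\{\delta(x,a)+r(a)g:g\in\Gamma\}\cup\{\delta(x,o)\pm r(a)e^g:g\in\Gamma\}.\]
Write $s=\delta(z,w)=\delta(x,w)-\delta(x,z)$ and $J=j(a,w)$.

\emph{Case I: $J\le C$.} Here $|\delta(x,w)-\delta(x,a)|\le\delta(a,w)\le Je^Cr(a)$ and $r(a)\le e^Cr(w)$. The first family of thresholds gives
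\[s\le\gamma(Je^C+\eta)\,r(a)\le\tfrac{\eps}{6}(J+\eta)\,r(w)\le r(w)/2.\]
Therefore $r(z)\ge r(w)/2$, and $j(z,w)\le2s/r(w)\le\eps J+\eta$.

\emph{Case II: $J>C$.} Let $m=\min\{r(z),r(w)\}$. If $s\le3m$, then $j(z,w)\le\ln4\le\eps J$. So assume that $s>3m$.

The numbers $\delta(x,z)-\delta(x,o)$ and $\delta(x,w)-\delta(x,o)$ differ by $s$, and one of them has absolute value at most $m$. The interval between them thus contains $(m,s-m)$ or its negative. By the second family of thresholds, the interval
\[I=\Bigl(\ln\frac{m}{r(a)},\ \ln\frac{s-m}{r(a)}\Bigr)\]
avoids $\Gamma$.

Either $r(w)=m$ or $s-m\le r(w)\le s+m$. Hence $\ln(r(w)/r(a))$ is within $\ln2$ of an endpoint of $I$. By Claim~\ref{cl:metric}, this endpoint has absolute value at most $J+1$. Therefore $I$ has length at most $\gamma(J+2)$, and
\[j(z,w)=\ln\frac{s+m}{m}\le\gamma(J+2)+\ln2\le\eps J.\qedhere\]
\end{proof}

\paragraph{Choosing the centres.} Run Kruskal's algorithm on the integer weights and record its merges in a binary tree. We identify a node $K$ with its set of vertices. If $K$ is internal, let $\mu(K)$ be the weight of the edge that creates it. Any two vertices of $K$ are within distance $(n-1)\mu(K)$. Every edge leaving a child of $K$ has weight at least $\mu(K)$.

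Decompose this tree into heavy paths, and call the leaf of a heavy path its \emph{centre}. Let $\mathcal O(p)$ be the set of centres of the heavy paths whose top node contains $p$. Then $|\mathcal O(p)|=O(\log n)$. We define
\[\Theta(x,a)=\bigcup_{o\in\mathcal O(x)\cup\mathcal O(a)}\Theta(x,a,o).\]

\begin{proof}[Proof of Lemma~\ref{lem:bands}]
For an internal node $K$, let $K^+$ be its highest ancestor with $\mu(K^+)\le n^2\mu(K)$, possibly $K$ itself. Let $o(K)$ be the centre of the heavy path through $K^+$.

At most $|F|-1$ nodes $K$ are lowest common ancestors of two or more vertices of $F$. For each of them, cut the given shortest path at a vertex nearest to $o(K)$. This produces at most $|F|$ parts. If $N>|F|^3$, there are indices $1\le i<l$ such that $x_i$ and $x_l$ lie in the same part and $(a_{i-1},a_i)=(a_{l-1},a_l)$.

Let $F'=\{a_k,w_k:i\le k\le l\}$. This set contains $a_{i-1}$, and it has at least two elements because $w_i\ne a_{i-1}$. Let $K$ be its lowest common ancestor, let $o=o(K)$, and let $\Delta$ be the diameter of $F'$ under $j_o$. Two vertices of $F'$ are at distance at least $\mu(K)$, and $r_o\le n^3\mu(K)$ on $F'$. Hence $\Delta\ge\ln(1+n^{-3})\ge1/(2n^3)$, that is, $\eta\le\eps\Delta$.

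Clearly $o\in\mathcal O(p)$ for all $p\in F'$. We claim that also $o\in\mathcal O(x_k)$ for $i\le k\le l$. Let $K'$ be the top node of the heavy path with centre $o$. We must show that $x_k\in K'$, which is trivial if $K'$ is the root.

Otherwise, let $\mu'>n^2\mu(K)$ be the value of $\mu$ at the parent of $K'$, and let $o'$ be the centre of the parent's heavy path. Then $o'$ lies in the parent but not in $K'$. So every $p\in F'$ satisfies $\mu'\le r_{o'}(p)\le n\mu'$ and $o'\in\mathcal O(p)$. It follows that $j_{o'}(a_{k-1},w_k)\le n\mu(K)/\mu'\le1/n$. Condition (i) and Claim~\ref{cl:threshold} give $j_{o'}(x_k,w_k)\le2\eps/n$, and therefore
\[\delta(x_k,w_k)\le(e^{2\eps/n}-1)\,n\mu'<\mu'.\]
Every edge leaving $K'$ has weight at least $\mu'$, so $x_k\in K'$ as claimed.

We may now apply Claim~\ref{cl:threshold} with centre $o$ to both conditions. For $i\le k\le l$, all vertices of $\pi(x_k,w_k)$ lie in one band by (i). Hence
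\[j_o(x_k,w_k)\le2\eps\Delta\qquad\text{and}\qquad j_o(z_k,w_k)\le2\eps\Delta.\]
By (ii), $j_o(z_k,a_k)\le\eps\,j_o(x_k,a_k)+\eps\Delta$. The triangle inequality gives $j_o(x_k,a_k)\le5\eps\Delta+\eps\,j_o(x_k,a_k)$, so $j_o(x_k,a_k)\le6\eps\Delta$.

Since $a_i=a_l$, we have $j_o(x_i,x_l)\le12\eps\Delta$. By Claim~\ref{cl:metric}, any two of $x_i,\dots,x_l$ are within $36\eps\Delta$ under $j_o$. Every vertex of $F'$ is within $6\eps\Delta$ of one of them. Thus $\Delta\le48\eps\Delta$, which contradicts $\Delta>0$.
\end{proof}

\section{Conclusions and Open Problems}

For any constant number of edge failures, we obtained optimal size and almost constant query time for bounded weights. For arbitrary weights, we obtained constant query time and size within a polylogarithmic factor of optimal. Three questions remain.
\begin{enumerate}
\item Can size $O(n^2)$ and query time $O(1)$ be achieved together? Our recursion over strides has depth $\Theta(\log^*n)$ at size $O(n^2)$.
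\item Does Theorem~\ref{thm:bounded} hold for arbitrary weights? Our rulers for that case have $\mathrm{polylog}(n)$ values even on short paths, so the recursion does not reduce their cost.
\item Do our bounds extend to vertex failures or to directed graphs? We rely on Theorem~\ref{thm:restore} and on the symmetry of distances.
\end{enumerate}

\end{document}
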